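\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\title[Control problem for Kramers--Fokker--Planck equations]
{Control problem for Kramers--Fokker--Planck equations with non-quadratic
potentials: a sharp Gevrey threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

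\begin{document}

\begin{abstract}
We show that null-controllability of the Kramers--Fokker--Planck equation
depends on the regularity of the external potential. In one space dimension,
for bounded forces of Gevrey order $s<2$, a spatial region controls the equation
if and only if it is thick. For $s>2$, and in the smooth class, a generic
potential makes null-controllability fail in every dimension and every time,
even if the control acts at all positions outside an arbitrarily small ball.
Analytic perturbations of quadratic potentials are null-controllable in every
dimension from thick sets and, in the confining case, from certain sets of
finite volume.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the controlled Kramers--Fokker--Planck equation
\begin{equation}\label{eq:KFP}
 \Bigl(\partial_t+v\cdot\nabla_x-\nabla V(x)\cdot\nabla_v-\Delta_v
 +\frac{|v|^2}{4}-\frac d2\Bigr)u=\one_\omega f,
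 \qquad (x,v)\in\R^d\times\R^d .
\end{equation}
The natural control sets are of the form $\omega=E\times\R^d$: one acts on the
particles located in $E$, whatever their velocity.

If $V$ is a quadratic form, \eqref{eq:KFP} is a principal application of the
control theory of quadratic differential operators. It is then null-controllable
in every time from every thick set \cite{BJP,Al}. Dicke, Seelmann and Veseli\'c
\cite{DSV} showed that even sets of finite volume suffice in the confining case.
These results use the quadratic structure in an essential way, and we ask what
remains of them for other potentials.

The heat equation suggests that everything remains, since bounded lower order
terms do not affect its null-controllability \cite{FI}. This expectation turns
out to be wrong. An arbitrarily small $C_c^\infty$ perturbation of a quadratic
potential can destroy null-controllability for all times, even when $E$ is the
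complement of a tiny ball, and the failure is generic. In dimension one we locate
the transition: it occurs at Gevrey order $2$.

Here is a heuristic explanation of this exponent. Transport drives a mode of
spatial frequency $\xi$ to high velocity frequencies, so that diffusion damps it
like $\exp(-ct^3\xi^2)$. A ripple $\eps\cos(2\xi x)$ in the potential converts
$\xi$ into $-\xi$ and reverses the drift, as in a plasma echo, cf.~\cite{MV}.
If this happens every $h$ units of time, each round costs a factor
$\eps\exp(-ch^3\xi^2)$. The best choice of $h$ gives the decay rate
\[
 \lambda\approx\bigl(\xi\log(1/\eps)\bigr)^{2/3}.
\]
Gevrey regularity of order $s$ allows $\log(1/\eps)\approx\xi^{1/s}$, and then
$\lambda\ll\xi$ exactly if $s>2$. In that case a wave packet with tails of size
about $e^{-c\xi}$ is much larger at the final time than it ever is on $\omega$.

The paper is organized as follows. Section~\ref{sec:model} fixes the setting and
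reviews earlier work, and Section~\ref{sec:main} states the three main theorems.
Section~\ref{sec:diss} contains a dissipation estimate for Gevrey potentials and
further properties of the semigroup. In Section~\ref{sec:stat} we prove a
stationary inequality, which takes the place of the usual spectral inequality,
and deduce observability for $s<2$. Section~\ref{sec:neg} makes the echo
mechanism rigorous. Analytic potentials and some consequences are treated in
Section~\ref{sec:appl}. The appendix collects the facts on well-posedness that
we use.

\section{Model, previous results, and goals}\label{sec:model}

All potentials are real and smooth, with bounded second derivatives. On
$\cH=L^2(\R^{2d})$ put
\[
 N=-\Delta_v+\frac{|v|^2}4-\frac d2\ge0,\qquad
 K_V=N+v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad \cT_V(t)=e^{-tK_V}.
\]
This is a contraction semigroup, and we drop the index $V$ where possible. We
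write $\norm u_\omega=\norm{\one_\omega u}$. The space $\cH^1$ carries the norm
$\norm{(N+1)^{1/2}u}$, and $\cH^{-1}$ is its dual. The Fourier variables of
$(x,v)$ are $(k,\eta)$. The letters $c,C$ denote positive constants that may
change from line to line.

We call $K_V$ \emph{observable} from a measurable set $\omega$ in time $T$ if
\[
 \norm{\cT(T)g}\le C_{\rm obs}\,I(T)\quad\text{for all }g\in\cH,
 \qquad\text{where}\quad I(T)^2=\int_0^T\norm{\cT(t)g}_\omega^2\,dt .
\]
The reflection $v\mapsto-v$ conjugates $K_V$ to its adjoint. By duality,
\eqref{eq:KFP} is therefore null-controllable from $\omega$ if and only if $K_V$
is observable from the reflected set. Our hypotheses on $\omega$ are invariant
under this reflection, so each result below is also a result on
null-controllability.

Let $\Lambda_L(y)$ be the cube of side $L$ centred at $y$. A measurable set
$E\subset\R^m$ is \emph{thick} if, for some $\gamma,L>0$, we have
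$|E\cap\Lambda_L(y)|\ge\gamma L^m$ for all $y$. Thickness characterizes the
control sets of the free heat equation \cite{EV,WWZZ}.

For the Kolmogorov equation without force, null-controllability was proved in
\cite{BZ,LM,Zh} by Fourier analysis in $x$. Quadratic operators are treated in
\cite{BP,BJP,Al,DSV}, by comparison with the Laplacian or a (partial) harmonic
oscillator. For non-quadratic $V$ there is an extensive spectral and regularity
theory, see \cite{HN} and, for a recent short-time parametrix, \cite{ABL}. We
know of no earlier result, positive or negative, on null-controllability of
\eqref{eq:KFP} with a non-quadratic potential.

The closest negative result is Koenig's \cite{Koe}. He used Gaussian wave packets
to disprove null-controllability when frequency $\xi$ decays at a rate $o(\xi)$,
as for weakly dissipative fractional heat equations or for transport by
$v^2\partial_x$. We take over this principle. Our task is to produce slow decay
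by a perturbation that leaves the transport $v\cdot\nabla_x$ and the diffusion
unchanged.

We use the following two uncertainty relations.

\begin{proposition}[\cite{Kov}]\label{prop:Kov}
If $E\subset\R^m$ is thick with parameters $\gamma,L$, and $f\in L^2(\R^m)$ has
Fourier support in the ball of radius $M$ about $0$, then
$\norm f\le(C/\gamma)^{C(1+LM)}\norm f_E$ with $C=C(m)$.
\end{proposition}

\begin{proposition}[Vessella; see {\cite[Theorem 4]{AEWZ}}]\label{prop:Ves}
Let $B\subset\R^m$ be a ball of radius $R$, and let $E\subset B$ satisfy
$|E|\ge\gamma|B|$. If $|\partial^\alpha f|\le M|\alpha|!\,\delta^{-|\alpha|}$ on
$2B$ for all $\alpha$, then
$\norm f_{L^\infty(B)}\le C\norm f_{L^2(E)}^\theta M^{1-\theta}$. Here $C$ and
$\theta\in(0,1)$ depend only on $m,R,\gamma,\delta$.
\end{proposition}

Observability will be obtained from Miller's telescoping argument \cite{Mi}.

\begin{lemma}\label{lem:tele}
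Suppose that there are $p,c,C>0$ and $\theta\in(0,1]$ such that
\[
 \norm{\cT(t)g}\le e^{Ct^{-p}}I(t)^\theta+e^{-ct^{-p}}
\]
for all small $t$ and all $\norm g=1$. Then $K_V$ is observable in every time
$T>0$, with $C_{\rm obs}\le\exp(C'(1+T^{-p}))$.
\end{lemma}

\begin{proof}
By Young's inequality we may take $\theta=1$. Squaring gives $D>0$ such that
\[
 e^{-Dt^{-p}}\norm{\cT(t)g}^2-e^{-(D+c)t^{-p}}\norm g^2\le I(t)^2
\]
for small $t$ and all $g$. Let $q^p=D/(D+c)$, and apply this on the intervals
$[q^{j+1}T,q^jT]$, $j\ge0$. The left-hand sides telescope, which proves the claim
for small $T$. Larger times follow by contractivity.
\end{proof}

\section{Main results}\label{sec:main}

For $1\le s<\infty$ and $R>0$ let
\[
 [W]_{s,R}=\sup_\alpha R^{|\alpha|}(\alpha!)^{-s}\norm{\partial^\alpha W}_\infty .
\]
The Gevrey class $G^s$ consists of the functions on $\R^d$ for which this is
finite for some $R$. Let $X_s$ be the Fr\'echet space of real functions for which
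it is finite for all $R$, and let $X_\infty=C_b^\infty(\R^d;\R)$. Then
$G^{s'}\subset X_s\subset G^s$ for real functions and $s'<s$. The class $G^1$
consists of the functions that are bounded and holomorphic in a complex strip.
For $s>1$, the class $G^s$ contains cutoff functions.

\begin{theorem}[Observability below the threshold]\label{thm:pos}
Let $d=1$ and $V'\in G^s$ with $1\le s<2$. Let $E\subset\R$ be measurable and
$T>0$. Then $K_V$ is observable from $E\times\R$ in time $T$ if and only if $E$
is thick.
\end{theorem}

The exponent $2$ cannot be increased. Above it, observability fails even for the
largest control sets.

\begin{theorem}[Generic failure above the threshold]\label{thm:neg}
Let $d\ge1$ and $2<s\le\infty$, and let $Q$ be a real quadratic form on $\R^d$,
possibly zero. For all $W$ in a dense $G_\delta$ subset of $X_s$, there is no
ball $B\subset\R^d$ and no time $T>0$ for which $K_{Q+W}$ is observable from
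$(\R^d\setminus B)\times\R^d$.
\end{theorem}

Analytic perturbations preserve observability in all dimensions. Put
$\varrho(x,v)=|v|+|\nabla V(x)|$ and $\omega_x=\{v:(x,v)\in\omega\}$.

\begin{theorem}[Analytic potentials]\label{thm:an}
Let $d\ge1$ and $V=Q+W$, where $Q$ is a real quadratic form and
$\nabla W\in G^1$.
\begin{enumerate}[(a)]
\item $K_V$ is observable in every time from every thick set
$\omega\subset\R^{2d}$, with $C_{\rm obs}\le\exp(C(1+T^{-3}))$.
\item $K_V$ is observable in every time from $\omega$ if there are a thick set
$E\subset\R^d$, $L>0$, $\gamma\in(0,1)$ and $a\in[0,2/3)$ such that
\[
 |\omega_x\cap\Lambda_L(v)|\ge\gamma^{1+\varrho(x,v)^a}L^d
 \quad\text{for all }x\in E,\ v\in\R^d .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We do not decide the endpoint $s=2$ for $d=1$, nor the range $1<s\le2$ for
$d\ge2$.
\end{remark}

\section{Dissipation estimate}\label{sec:diss}

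\subsection{Smoothing effects}

We first describe the Fourier weights that are compatible with multiplication by
a Gevrey function.

\begin{lemma}\label{lem:mult}
Let $F\in G^s$. There are $\delta,C>0$ such that
$\norm{e^{\Phi(D_x)}Fe^{-\Phi(D_x)}}\le C$ on $L^2(\R^d)$ for every bounded real
function $\Phi$ with $|\Phi(k)-\Phi(k')|\le\delta|k-k'|^{1/s}$.
\end{lemma}

\begin{proof}
Let $F=\sum_{j\ge0}F_j$ be a Littlewood--Paley decomposition. Bernstein's
inequality, with an optimal number of derivatives, gives
$\norm{F_j}_\infty\le C\exp(-c2^{j/s})$. Divide frequency space into cubes of
side $2^j$. Multiplication by $F_j$ couples each cube to boundedly many
neighbours, on whose union $\Phi$ varies by at most $C\delta2^{j/s}$. The
conjugate of $F_j$ thus has norm at most $C\exp((C\delta-c)2^{j/s})$, which is
summable for small $\delta$.
\end{proof}

The weight in the next proof is a truncation of Kolmogorov's multiplier,
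cf.~\cite{MX}.

\begin{theorem}\label{thm:diss}
Let $V=Q+W$ with $Q$ quadratic and $\nabla W\in G^s$. For all large $\Theta$ and
all $t\ge h:=\Theta^{-(2s-1)/3}$,
\[
 \norm{\one_{\{|D_x|\ge\Theta^s\}}\cT(t)}
 +\norm{\one_{\{|D_v|\ge\Theta^{(s+1)/3}\}}\cT(t)}\le Ce^{-c\Theta}.
\]
The constants depend only on $d,s,Q$ and the Gevrey bounds of $\nabla W$.
\end{theorem}

\begin{proof}
It suffices to treat $t=h$. For $0\le t\le h$ and small $\delta>0$ put
\[
 p(t,k,\eta)=\int_0^t|\eta+\sigma k|^2\,d\sigma,\qquad
 \Phi=\delta\min(p,\Theta).
\]
We have $(\partial_t-k\cdot\nabla_\eta)p=|\eta|^2$. Together with the
Cauchy--Schwarz inequality this gives, almost everywhere,
\[
 0\le(\partial_t-k\cdot\nabla_\eta)\Phi\le\delta|\eta|^2,\qquad
 |\nabla_\eta\Phi|\le2\delta\sqrt{h\Theta},\qquad
 |\nabla_k\Phi|\le2\delta\sqrt{h^3\Theta}=2\delta\Theta^{1-s}.
\]
In particular, the increment of $\Phi$ between $k$ and $k'$ is at most
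\[
 \min(\delta\Theta,\,2\delta\Theta^{1-s}|k-k'|)\le2\delta|k-k'|^{1/s}.
\]
So Lemma~\ref{lem:mult} applies to $\nabla W$, uniformly in $(t,\eta)$.

Let $w=e^{\Phi(t,D_x,D_v)}\cT(t)g$. On the Fourier side,
$v\cdot\nabla_x-\nabla Q\cdot\nabla_v$ becomes
$-k\cdot\nabla_\eta+\nabla Q(\eta)\cdot\nabla_k$. Conjugation by $e^\Phi$ lowers
the real part of the form of $N$ by $|\nabla_\eta\Phi|^2/4$. The energy identity
therefore yields
\[
 \frac12\frac d{dt}\norm w^2+\langle Nw,w\rangle
 \le\delta\norm{\nabla_vw}^2+C\norm{\nabla_vw}\norm w+h\Theta\norm w^2 .
\]
Hence $\norm{w(h)}\le Ce^{h^2\Theta}\norm g$. Since
\[
 p(h,k,\eta)\ge\max\bigl(h|\eta|^2/4,\ h^3|k|^2/12\bigr),
\]
we have $\Phi(h)\ge\delta\Theta/12$ on both frequency regions in the statement.
As $h\to0$ for $\Theta\to\infty$, the claim follows.
\end{proof}

\subsection{Localization along trajectories}

Let $\beta$ be a standard Brownian motion in $\R^d$, and define
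\[
 X_t=x-\int_0^t\Xi_\sigma\,d\sigma,\qquad
 \Xi_t=v+\int_0^t\nabla V(X_\sigma)\,d\sigma+\sqrt2\,\beta_t .
\]
For bounded measurable $\Gamma(x)\ge0$ the Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
 e^{-t(K+\Gamma)}g(x,v)=\mathbb E\Bigl[g(X_t,\Xi_t)
 \exp\int_0^t\Bigl(\frac d2-\frac{|\Xi_\sigma|^2}4-\Gamma(X_\sigma)\Bigr)
 d\sigma\Bigr].
\end{equation}
For each Brownian path, the map $(x,v)\mapsto(X_t,\Xi_t)$ preserves Lebesgue
measure. By Minkowski's inequality, the paths with
$\sup_{[0,t]}|\sqrt2\beta|>r$ thus contribute an operator of norm at most
\begin{equation}\label{eq:bad}
 Ce^{-cr^2/t},\qquad 0<t\le1.
\end{equation}
The remaining paths can be estimated deterministically.

\begin{lemma}\label{lem:loc}
Let $\rho,b>0$ and $\norm{\nabla V}_\infty\le C_0$. For small $h$, depending only
on $\rho,b,C_0$, we have
\begin{align}
 \norm{\one_{\{|x|\ge2\rho\}}\cT(t)\one_{\{|x|\le\rho,\,|v|\le b/h\}}}
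 &\le Ce^{-c/h^3}&&\text{for }0\le t\le\rho h/(4b),\label{eq:E1}\\
 \norm{\one_{\{|x|\le\rho,\,|v|\ge b/h\}}\cT(t)\one_{\{|x|\le2\rho\}}}
 &\le Ce^{-c/h^3}&&\text{for }t=8\rho h/b.\label{eq:E2}
\end{align}
\end{lemma}

\begin{proof}
Use \eqref{eq:bad} with $r=b/(4h)$. On the remaining paths
$|\Xi_\sigma-v|\le b/(2h)$ for $\sigma\le t$. In \eqref{eq:E1}, the condition
$|\Xi_t|\le b/h$ then forces $|X_t-x|\le\rho/2$. In \eqref{eq:E2}, the condition
$|v|\ge b/h$ forces $|X_t-x|\ge4\rho$. In either case these paths contribute
nothing.
\end{proof}

\begin{lemma}\label{lem:conf}
For $0<t\le1$ and $R>0$ we have
$\norm{\one_{\{\varrho>R\}}\cT(t)}\le Ce^{-ct^3R^2}$.
\end{lemma}

\begin{proof}
Use \eqref{eq:bad} with $r=tR/14$, and let $A=\norm\Xi_{L^2(0,t)}$. On the
remaining paths $|X_\sigma-x|\le\sqrt t\,A$, so that
\[
 |\Xi_\sigma-v-\sigma\nabla V(x)|\le Ct^{3/2}A+r.
\]
If $\varrho(x,v)>R$, the function $\sigma\mapsto v+\sigma\nabla V(x)$ has norm at
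least $t^{3/2}R/7$ in $L^2(0,t)$. Hence $A\ge ct^{3/2}R$, and the factor
$e^{-A^2/4}$ in \eqref{eq:FK} gives the claim.
\end{proof}

\subsection{Analyticity in time}

The next lemma is proved by a complex dilation of time and velocity that leaves
the position unchanged.

\begin{lemma}\label{lem:time}
Let $d=1$ and let $V'$ be bounded. For $0<t\le1$, the semigroup extends
holomorphically to the disc $|t'-t|<ct^2$, with norm at most $C$.
\end{lemma}

\begin{proof}
For complex $|\zeta|<\delta$ let $m(\sigma)=1+\zeta\sigma(t-\sigma)/t$. On
$[0,t]$ consider
\[
 \partial_\sigma w+v\partial_xw-m^3\partial_v^2w
 +\Bigl(\frac{v^2}{4m}-\frac m2\Bigr)w-m^2V'\partial_vw
 +\frac{m'}m\,v\partial_vw=0,\qquad w(0)=g .
\]
The operator differs from $K$ by a term of norm $O(\delta)$ from $\cH^1$ to
$\cH^{-1}$. For small $\delta$, the value $w(t)$ is therefore holomorphic in
$\zeta$ and bounded by $C\norm g$, see Appendix~\ref{app}. For real $\zeta$ the
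solution is
\[
 w(\sigma,x,v)=\Bigl[\cT\Bigl(\int_0^\sigma m\Bigr)g\Bigr]\bigl(x,v/m(\sigma)\bigr).
\]
Thus $w(t)=\cT(t+\zeta t^2/6)g$ for real $\zeta$.
\end{proof}

\section{Stationary inequality}\label{sec:stat}

In this section $d=1$ and $V'\in G^s$ with $1\le s<2$. We put $\eps=(2-s)/100$.
The matrix $Z$ below will later represent the time derivative.

\begin{theorem}\label{thm:stat}
Let $E$ be thick and $\omega=E\times\R$. For all sufficiently large $\lambda$ the
following holds. If $Z$ is a constant $n\times n$ matrix, of any size, with
\begin{equation}\label{eq:Z}
 \norm Z\le\lambda,\qquad\norm{[Z,Z^*]}\le\lambda^{5/4},
\end{equation}
then every $u\in\mathcal D(K)^n$ satisfies
\[
 \norm u\le\exp(\lambda^{1-3\eps})\bigl(\norm u_\omega+\norm{(K+Z)u}\bigr).
\]
\end{theorem}

We treat small, intermediate and large velocities separately. The parameters are
\[
 M=\lambda^{1/2+\eps},\quad v_1=\lambda^{10\eps},\quad
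 v_2=\lambda^{1/3-\eps},\quad\mu=\lambda^{1/2-3\eps},\quad
 \Psi(v)=\mu|v|^{3/2+\eps}.
\]
They satisfy
\begin{equation}\label{eq:par}
 \Psi(v_1)\ge\lambda^\eps Mv_1,\qquad\Psi(2v_2)\le C\lambda^{1-4\eps},\qquad
 v_2^3=\lambda^{1-3\eps}.
\end{equation}

\subsection{A Carleman estimate in the velocity}

At intermediate velocities only the boundedness of $V'$ is needed. We regard the
equation as a heat equation in which $x$ is the time variable.

\begin{lemma}\label{lem:Carl}
For large $\lambda$, $Z$ as in \eqref{eq:Z}, and $u\in C_c^\infty$ supported in
$\{v_1/2\le|v|\le2v_2\}$, we have $\norm{e^\Psi u}\le\norm{e^\Psi(K+Z)u}$.
\end{lemma}

\begin{proof}
By the reflection $(x,v)\mapsto(-x,-v)$ it suffices to consider $v>0$. With
$y=\frac23v^{3/2}$,
\[
 v^{-1}(K+Z)=\partial_x-\partial_y^2+P(y)+b\,\partial_y,\qquad
 P=v^{-1}\Bigl(Z+\frac{v^2}4-\frac12\Bigr),\quad |b|^2\le\frac Cv .
\]
Put $\psi(y)=\Psi(v)$ and $w=e^\psi u$, and let primes denote $y$-derivatives.
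Split $P=P_s+P_a$ into its Hermitian and skew-Hermitian parts. On $L^2(dx\,dy)$,
the conjugate of $\partial_x-\partial_y^2+P$ by $e^\psi$ is the sum of
\[
 S=-\partial_y^2-\psi'^2+P_s\qquad\text{and}\qquad
 A=\partial_x+2\psi'\partial_y+\psi''+P_a ,
\]
which are symmetric and skew-symmetric, respectively. Hence
$\norm{(S+A)w}^2\ge\langle[S,A]w,w\rangle$. Computing the commutator, we bound
this from below by
\begin{multline*}
 \iint\Bigl(4\psi''\bigl(|w'|^2+\psi'^2|w|^2\bigr)-|\psi''''||w|^2\\
 -2\norm{P'}\bigl(\psi'|w|^2+|w||w'|\bigr)
 -\tfrac12\norm{[P,P^*]}|w|^2\Bigr)dx\,dy .
\end{multline*}
On the support of $w$ we have
\[
 \psi'\ge\mu,\qquad \psi''=\frac{2\eps\psi'}{3y},\qquad
 v\psi'^2\ge\tfrac12\lambda^{1+4\eps},\qquad
 \psi''\psi'^2\ge c\lambda^{3/2-9\eps}v^{-3/2}.
\]
Therefore, uniformly as $\lambda\to\infty$,
\begin{gather*}
 \norm{P'}\le\frac{C\lambda}{vy}=o(\psi'\psi''),\qquad
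 \norm{[P,P^*]}\le\frac{\lambda^{5/4}}{v^2}=o(\psi''\psi'^2),\\
 |\psi''''|=o(\psi''\psi'^2),\qquad |b|^2=o(\psi'').
\end{gather*}
The first term thus absorbs all others, and also the contribution
$b(w'-\psi'w)$ of $b\,\partial_y$. We obtain
\[
 \iint\psi''\psi'^2e^{2\psi}|u|^2\,dx\,dy
 \le C\iint v^{-2}e^{2\psi}|(K+Z)u|^2\,dx\,dy .
\]
Since $dy=v^{1/2}dv$, $v\ge1$, and $\psi''\psi'^2\to\infty$ uniformly, the lemma
follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stat}}

As $C_c^\infty$ is a core, we may assume $u\in C_c^\infty$. Put $f=(K+Z)u$. For
bounded $\Gamma(x)\ge0$ and $h>0$ we have
\begin{equation}\label{eq:Duh}
 u=e^{-hZ}e^{-h(K+\Gamma)}u
 +\int_0^he^{-tZ}e^{-t(K+\Gamma)}(f+\Gamma u)\,dt .
\end{equation}

\emph{Small velocities.} Let $\Theta=M^{3/(s+1)}$ and
$h=\Theta^{-(2s-1)/3}=\Theta/M^2$. Then $h\lambda=o(\Theta)$, so
\eqref{eq:Duh} with $\Gamma=0$ and Theorem~\ref{thm:diss} give
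\[
 \norm{\one_{\{|D_v|\ge M\}}u}\le Ce^{-c\Theta}\norm u+e^\Theta\norm f .
\]
The set $\{|v|\ge2v_1\}$ is thick with $L=8v_1$ and $\gamma=1/2$. By
Proposition~\ref{prop:Kov} in the variable $v$,
\[
 \norm u\le e^{CMv_1}\bigl(\norm u_{\{|v|\ge2v_1\}}
 +\norm{\one_{\{|D_v|\ge M\}}u}\bigr).
\]
At this point we use $s<2$. It gives
$\Theta\ge\lambda^{1/2+(2-s)/6}$, whereas $Mv_1=\lambda^{1/2+11\eps}$, so that
$Mv_1=o(\Theta)$. Since also $\Theta\le M^{3/2}\le\lambda^{1-4\eps}$, absorption
yields
\begin{equation}\label{eq:small}
 \norm u\le e^{CMv_1}\norm u_{\{|v|\ge2v_1\}}+e^{C\lambda^{1-4\eps}}\norm f .
\end{equation}

\emph{Intermediate velocities.} Let $\chi_1(v)$ be a cutoff with bounded
derivative. Taking the real part of $\langle f,\chi_1^2u\rangle$ gives
\[
 \norm{\chi_1\partial_vu}^2\le C\lambda\norm u^2_{\operatorname{supp}\chi_1}
 +C\norm f^2 .
\]
Apply Lemma~\ref{lem:Carl} to $\chi(v)u$, where $\chi=1$ for
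$v_1\le|v|\le v_2$ and $\chi$ is supported within distance $1$ of this set. We
estimate $[K,\chi]u$ by the preceding inequality. Since
$\Psi(2v_1)\ge2\Psi(v_1)$, the result is
\begin{equation}\label{eq:mid}
 \norm u_{\{|v|\ge2v_1\}}\le C\lambda e^{-\Psi(v_1)}\norm u
 +e^{C\lambda^{1-4\eps}}\bigl(\norm u_{\{|v|\ge v_2/2\}}+\norm f\bigr).
\end{equation}

\emph{Large velocities.} Let $\gamma,L$ be thickness parameters of $E$. Take
$\Gamma=v_2^4\one_E$ and $h=4L/v_2$, and use \eqref{eq:bad} with $r=v_2/8$. If
$|v|\ge v_2/2$, then on the remaining paths $\Xi$ stays between $v/2$ and $3v/2$.
Thus $X$ moves monotonically through an interval of length at least
$|v|h/2\ge L$, and it spends time at least $\gamma h/6$ in $E$. By
\eqref{eq:FK},
\[
 \norm{\one_{\{|v|\ge v_2/2\}}e^{-h(K+\Gamma)}}\le Ce^{-cv_2^3}.
\]
As $h\lambda=4L\lambda^{2/3+\eps}$, formula \eqref{eq:Duh} gives
\begin{equation}\label{eq:large}
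 \norm u_{\{|v|\ge v_2/2\}}\le Ce^{-cv_2^3}\norm u
 +e^{C\lambda^{1-4\eps}}\bigl(\norm u_\omega+\norm f\bigr).
\end{equation}

Insert \eqref{eq:large} into \eqref{eq:mid}, and the result into
\eqref{eq:small}. By \eqref{eq:par}, the total coefficient of $\norm u$ on the
right tends to zero. This proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:pos}}

Let $E$ be thick, $\norm g=1$, $u(\cdot)=\cT(\cdot)g$, and let $t$ be small. By
Lemma~\ref{lem:time}, $u$ is holomorphic and bounded by $C$ on the disc
$|t'-t/2|<4r$, where $r=ct^2$. Put $n=\lceil t^{-p}\rceil$ and $\lambda=2n/r$. We
fix $p$ so large that $\lambda^{1-3\eps}\le n/10$ for all small $t$. Define
$U=(U_0,\dots,U_n)$ and $Z$ by
\[
 U_j=\binom nj^{-1/2}\frac{(r/2)^j}{j!}\,\partial_t^ju(t/2),\qquad
 (ZU)_j=\frac2r\sqrt{(j+1)(n-j)}\;U_{j+1},
\]
where $(ZU)_n=0$. Then $\norm Z\le\lambda$. The commutator $[Z,Z^*]$ is diagonal
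with entries $4(n-2j)/r^2$, so its norm is at most
$\lambda^2/n\le\lambda^{5/4}$. Thus \eqref{eq:Z} holds.

Since $K\partial_t^ju=-\partial_t^{j+1}u$, only the last component of $(K+Z)U$ is
non-zero. Cauchy's estimates give
\[
 \norm{(K+Z)U}\le C(n+1)r^{-1}2^{-n},\qquad
 \norm U_\omega\le2\max_{|t'-t/2|\le r}\norm{u(t')}_\omega .
\]
The primitive $\int_{t/2}^{t'}\one_\omega u$ is bounded by $C$ on the disc, and by
$I(t)$ on its real diameter. The two-constants theorem and Cauchy's estimate
therefore bound the last maximum by $Cr^{-1}I(t)^\theta$, with an absolute
$\theta\in(0,1)$. Theorem~\ref{thm:stat} now yields
\[
 \norm{u(t)}\le\norm{U_0}\le C(n+1)r^{-1}e^{n/10}\bigl(I(t)^\theta+2^{-n}\bigr),
\]
and Lemma~\ref{lem:tele} gives observability in every time.

Conversely, suppose that $K_V$ is observable from $E\times\R$ in time $T$ and
that $E$ is not thick. Choose $x_j$ with $|(E-x_j)\cap[-j,j]|\le1/j$. Along a
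subsequence, $V'(\cdot+x_j)$ converges locally uniformly to some
$V_\infty'\in G^s$. By \eqref{eq:energy} and dominated convergence, the translated
semigroups converge strongly to $\cT_{V_\infty}$. Moreover, $\one_{E-x_j}\to0$
strongly. The translated observability inequalities then give
$\cT_{V_\infty}(T)=0$. This contradicts \eqref{eq:FK} for positive $g$. \qed

\section{Lack of observability}\label{sec:neg}

Fix $2<s\le\infty$, and choose exponents with
\[
 \tfrac23(1+1/s)<\nu<\kappa<1 .
\]
In this section $\xi\to\infty$ is the large parameter, and
\[
 \lambda=\xi^\nu,\qquad\tau=\xi^\kappa,\qquad
 \Sigma=\xi(2\Z+1)+[-\xi/4,\xi/4].
\]
A quantity is \emph{negligible} if it is $O(e^{-c\tau})$ for some $c>0$. Factors
$e^{o(\tau)}$ do not affect this property.

\subsection{A slowly decaying eigenfunction}

Without potential, all eigenvalues of $K$ on functions with frequencies in
$\xi(2\Z+1)$ are at least $\xi^2$. We show that a very small ripple creates the
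eigenvalue $\lambda\ll\xi$. The constant $4/3$ below is familiar from the
pseudospectrum of the complex Airy operator.

\begin{proposition}\label{prop:eig}
Let $d=1$. For large $\xi$ there is a real $\eps$ with
\begin{equation}\label{eq:eps}
 |\eps|\le2\exp\bigl(-\tfrac43\lambda^{3/2}/\xi\bigr)
\end{equation}
such that, for $V=\eps\cos(2\xi x)$, the equation $K_V\psi=\lambda\psi$ has a
non-zero solution with
\[
 \psi(x+\pi/\xi,v)=-\psi(x,v),\qquad
 |\psi|+|\partial_v\psi|\le C_\xi(1+|v|)e^{-v^2/4}.
\]
\end{proposition}

\begin{proof}
Put $\ell=\sqrt\lambda$, $A=\frac23\lambda^{3/2}/\xi$ and $\mu=\xi\eps$. Since
$\nu>2/3$, the number $e^A$ grows faster than any power of $\xi$. We look for
$\psi=e^{-v^2/4-V/2}f$. The equation for $f$ is
\[
 (-\partial_v^2+v\partial_v+v\partial_x-V'\partial_v)f=\lambda f .
\]
With $f=\sum_{n\text{ odd}}e^{in\xi x}\int e^{i\eta v}\phi_n(\eta)\,d\eta$ it
becomes
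\begin{equation}\label{eq:sys}
 -\partial_\eta\bigl((\eta+n\xi)\phi_n\bigr)+(\eta^2-\lambda)\phi_n
 =\mu\eta(\phi_{n+2}-\phi_{n-2}).
\end{equation}
This system is compatible with $\phi_{-n}(\eta)=\phi_n(-\eta)$. We impose this
symmetry and solve for $\phi=(\phi_n)_{n=1,3,\dots}$ in the real Banach space
\[
 Y=\ell^1(L^1_*),\qquad L^1_*=L^1(\R,(1+|\eta|)d\eta).
\]
For $\phi\in Y$, both $f$ and $\partial_vf$ are bounded, as required.

\emph{Step 1: inversion of the left-hand side.} For $n\ge1$ let $R_n$ have the
kernel
\[
 R_n(\eta,p)=\frac1{|\eta+n\xi|}\exp\int_\eta^p\frac{\lambda-q^2}{q+n\xi}\,dq
\]
for $\eta$ between $-n\xi$ and $p$, and zero otherwise. Let $\eta_t$ solve
$\dot\eta_t=-(\eta_t+n\xi)$ with $\eta_0=p$. Then
\begin{equation}\label{eq:Rn}
 \int\varphi(\eta)R_n(\eta,p)\,d\eta
 =\int_0^\infty\varphi(\eta_t)
 \exp\Bigl(\int_0^t(\lambda-\eta_\sigma^2)\,d\sigma\Bigr)dt .
\end{equation}
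Integration by parts in $t$ shows that $R_n$ is a right inverse, in the sense of
distributions, of the operator on the left of \eqref{eq:sys}.

Take $\varphi=1+|\eta|$ in \eqref{eq:Rn}, and restrict the integral to an initial
time interval on which $\int(\lambda-\eta_t^2)_+dt\le\Gamma$. The result is at
most $2e^\Gamma$. Indeed, where $|\eta_t|\ge2\ell$ we have
$1+|\eta_t|\le\eta_t^2-\lambda$, and
\[
 \int_0^\infty(\eta_t^2-\lambda)_+
 \exp\Bigl(-\int_0^t(\eta_\sigma^2-\lambda)_+\,d\sigma\Bigr)dt\le1 .
\]
The time spent in $|\eta|\le2\ell$ is at most $8\ell/\xi$, and
$(1+2\ell)\,8\ell/\xi\le1$.

For $n=1$, crossing either $[0,\ell]$ or $[-\ell,0]$ contributes
$A+O(\lambda^2/\xi^2)=A+o(1)$ to $\Gamma$. For $n\ge3$, crossing all of
$[-\ell,\ell]$ contributes at most $2A/3+o(1)$. Hence
$\norm{R_n}_{L^1\to L^1_*}\le3e^A$ for $n\ge3$. The same bound holds for the part
$\widetilde R_1$ of $R_1$ obtained by deleting the region $\eta<0<p$. On the
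deleted region the kernel factorizes:
$R_1=\widetilde R_1+\mathsf a\otimes\mathsf b$, where
\[
 \mathsf a(\eta)=R_1(\eta,0),\qquad
 \mathsf b(p)=\one_{\{p>0\}}\exp\int_0^p\frac{\lambda-q^2}{q+\xi}\,dq .
\]
These functions are non-negative, with $\norm{\mathsf a}_{L^1_*}\le3e^A$ and
$\mathsf b\le2e^A$.

\emph{Step 2: a scalar equation for $\mu$.} By Step 1 it suffices to solve
\begin{equation}\label{eq:fix}
 \phi=\mu\mathcal E\phi+\mu\mathcal L(\phi)\,\mathbf a,\qquad
 \mathbf a=(\mathsf a,0,0,\dots).
\end{equation}
Here $\mathcal E$ collects the terms containing $\widetilde R_1,R_3,R_5,\dots$,
and
\[
 \mathcal L(\phi)=\int_0^\infty p\,\mathsf b(p)
 \bigl(\phi_3(p)-\phi_1(-p)\bigr)dp .
\]
The norms of $\mathcal E$, $\mathcal L$ and $\mathbf a$ on $Y$ are all $O(e^A)$.
For $p\in[\ell-1,\ell]$ we have $\mathsf b(p)\ge e^A/2$ and
$\mathsf a(-p)\ge e^A/(2\xi)$. Therefore
\[
 B:=-\mathcal L(\mathbf a)=\int_0^\xi p\,\mathsf b(p)\,\mathsf a(-p)\,dp
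 \ge e^{2A}/\xi .
\]
For real $|\mu|\le2/B$ we have $\norm{\mu\mathcal E}\le1/2$, and
\[
 H(\mu):=\mu\mathcal L\bigl((1-\mu\mathcal E)^{-1}\mathbf a\bigr)
 =-\mu B+O(\mu^2e^{3A})=-\mu B+O(\xi^2e^{-A}).
\]
Thus $H(0)=0$ and $H(-2/B)>1$, so $H(\mu)=1$ for some $\mu\in(-2/B,0)$. Then
$\phi=(1-\mu\mathcal E)^{-1}\mathbf a$ is a non-zero solution of \eqref{eq:fix},
and $|\eps|=|\mu|/\xi\le2e^{-2A}$.
\end{proof}

\subsection{Wave packets}

We next superpose Bloch waves to obtain a localized approximate solution.

\begin{lemma}\label{lem:packet}
Let $V$ be as in Proposition~\ref{prop:eig}, and fix $T,\rho>0$. There is
$w\in C^1([1,T+2];\cH^1)$, with $x$-frequencies in $\Sigma$, such that, uniformly
in $t$,
\[
 e^{-o(\tau)}\le\norm{w(t)}\le\norm{w(t)}_{\cH^1}\le e^{o(\tau)},
\]
and both $\norm{(\partial_t+K_V)w(t)}$ and $\norm{w(t)}_{\{|x|\ge\rho\}}$ are
negligible.
\end{lemma}

\begin{proof}
Let $\cH_{\rm ap}$ be the space of functions
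$\sum_{n\text{ odd}}e^{in\xi x}f_n(v)$ with squared norm $\sum\norm{f_n}^2$, and
define $\cH^1_{\rm ap}$ accordingly. Normalize $\psi$ in $\cH_{\rm ap}$. Put
$K(\theta)=K_V+i\theta v$ and $z_0=8\tau^2/\xi$, so that $1\ll z_0=o(\tau)$. We
consider
\[
 \theta\in\mathcal R=\{|\Re\theta|\le\xi/4,\ |\Im\theta|\le\tau\},\qquad
 z\in\mathcal S=z_0+i[-\tau,\tau].
\]

\emph{Step 1: the resolvent.} Without the force term, $K(\theta)+z$ acts on the
$n$-th mode as $L_n=N+i(n\xi+\theta)v+z$. Choose $|\alpha|\le2\tau/\xi$ such that
$e^{i\alpha}(n\xi+\theta)$ is real. Then
\[
 \Re\,e^{i\alpha}\langle L_nf,f\rangle
 \ge\tfrac12\langle Nf,f\rangle+\tfrac14z_0\norm f^2 .
\]
By the Lax--Milgram theorem $L_n$ is invertible, and
$\norm{(N+1)^{1/2}L_n^{-1}}\le Cz_0^{-1/2}$ uniformly in $n$. Since
$\norm{V'}_\infty\le1$, a Neumann series gives the inverse
$R(\theta,z)\colon\cH_{\rm ap}\to\cH^1_{\rm ap}$ of $K(\theta)+z$. It is uniformly
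bounded and holomorphic in $\theta$, and $R(0,z)\psi=(z+\lambda)^{-1}\psi$. Define
\[
 U(t,\theta)=\frac1{2\pi i}\int_{\mathcal S}e^{zt+z^2/\tau}R(\theta,z)\psi\,dz,
 \qquad
 w(t)=\int_{-\xi/4}^{\xi/4}e^{-\theta^2/\xi}e^{i\theta x}U(t,\theta)\,d\theta .
\]
On $\mathcal R$ we have $\norm U_{\cH^1_{\rm ap}}\le e^{o(\tau)}$. Plancherel's
theorem gives
\begin{equation}\label{eq:Pl}
 \norm{w(t)}^2=2\pi\int_{-\xi/4}^{\xi/4}e^{-2\theta^2/\xi}
 \norm{U(t,\theta)}^2\,d\theta ,
\end{equation}
and the same holds for the $\cH^1$ norms. This proves the upper bound.

\emph{Step 2: the equation and the lower bound.} We have
\[
 (\partial_t+K(\theta))U=\frac{\psi}{2\pi i}\int_{\mathcal S}e^{zt+z^2/\tau}dz,
 \qquad
 U(t,0)=\frac{\psi}{2\pi i}\int_{\mathcal S}\frac{e^{zt+z^2/\tau}}{z+\lambda}\,dz .
\]
Extending $\mathcal S$ to the whole vertical line changes both integrals
negligibly. The first expression then equals
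$\sqrt{\tau/4\pi}\,e^{-\tau t^2/4}\psi$, which is negligible for $t\ge1$. By
Plancherel's theorem, so is $(\partial_t+K_V)w$.

In the second integral we move the line to $\Re z=-\tau/2$. This gives
$U(t,0)=e^{-\lambda t+\lambda^2/\tau}\psi$ up to a negligible error. Cauchy's
estimate yields $\norm{\partial_\theta U}\le e^{o(\tau)}$ for $|\theta|\le1$.
Hence $\norm{U(t,\theta)}\ge e^{-\lambda t}/4$ on a $\theta$-interval of length
$e^{-o(\tau)}$ about $0$. As $\lambda=o(\tau)$, the lower bound follows from
\eqref{eq:Pl}.

\emph{Step 3: localization.} For $x\ge\rho$ deform the $\theta$-contour to the
boundary of the upper half of $\mathcal R$. Since $|U|$ has period $\pi/\xi$ in
$x$, for $0<y=\Im\theta\le\tau$ we have
\[
 \norm{e^{i\theta x}U}_{L^2(\{x\ge\rho\}\times\R)}
 \le Cy^{-1/2}e^{-\rho y}\norm U .
\]
On the top side $y=\tau$ and $|e^{-\theta^2/\xi}|\le e^{o(\tau)}$. On the vertical
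sides $|e^{-\theta^2/\xi}|\le e^{-\xi/16+o(\tau)}$. All contributions are thus
negligible. For $x\le-\rho$ use the lower half of $\mathcal R$.
\end{proof}

\subsection{Adding a background potential}

Let $d\ge1$ and fix $T,\rho>0$. Choose a real $\chi\in G^{1/\kappa}$ that is
supported in $\{|x|\le\rho\}$ and equals $1$ on $\{|x|\le\rho/2\}$. With $\eps$
from Proposition~\ref{prop:eig}, put
\[
 W_\xi(x)=\eps\chi(x)\sum_{j=1}^d\cos(2\xi x_j).
\]
We have $\chi\in X_s$ and $[\cos(2\xi x_j)]_{s,R}\le\exp(s(2\xi R)^{1/s})$ for
finite $s$. Since $3\nu/2-1>1/s$, the bound \eqref{eq:eps} implies, also for
$s=\infty$,
\begin{equation}\label{eq:to0}
 W_\xi\to0\quad\text{in }X_s .
\end{equation}

\begin{proposition}\label{prop:hide}
Let $W_0\in G^1$ be real, and let $0<\delta<1$. For large $\xi$ there are
$z\in[1-\delta,1]$ and $g$ with $\norm g=1$ such that, for $V=zW_0+W_\xi$,
\[
 \norm{\cT_V(T)g}\ge e^{-o(\tau)},\qquad\text{while}\qquad
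 m:=\sup_{0\le t\le T}\norm{\cT_V(t)g}_{\{|x|\ge2\rho\}}
 \ \text{ is negligible.}
\]
\end{proposition}

\begin{proof}
Put $h=(\xi/2)^{-1/3}$. The right-hand sides in Lemma~\ref{lem:loc} are then
negligible.

\emph{Step 1: the initial datum.} Take $w$ from Lemma~\ref{lem:packet} with
radius $\rho/(2\sqrt d)$, and let $\mathbf w(t)=\prod_jw(t,x_j,v_j)$. Up to a
negligible error, $\mathbf w$ solves the equation with potential
$\eps\sum_j\cos(2\xi x_j)$, and it is negligible on $\{|x|\ge\rho/2\}$. Replacing
this potential by $W_\xi$ therefore adds a source that is negligible in
$\cH^{-1}$. By \eqref{eq:energy}, the difference
$\cT_{W_\xi}(t)\mathbf w(t')-\mathbf w(t+t')$ is negligible for
$1\le t'\le t+t'\le T+2$. Let $g=\mathbf w(2)/\norm{\mathbf w(2)}$. Then
\[
 \norm{\cT_{W_\xi}(T)g}\ge e^{-o(\tau)} .
\]
For each fixed $b>0$, apply \eqref{eq:E2} starting from $t'=2-8\rho h/b$. It shows
that
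\begin{equation}\label{eq:g}
 g\ \text{ is negligible outside }\ \{|x|\le\rho,\ |v|\le b/h\}.
\end{equation}

\emph{Step 2: the lower bound.} Let $g'$ be the normalization of
$\cT_{W_\xi}(T)g$. By Appendix~\ref{app}, the function
\[
 F(z)=\langle\cT_{zW_0+W_\xi}(T)g,g'\rangle
\]
extends to an entire function, bounded on $|z|\le2$ independently of $\xi$.
Moreover, $F(0)\ge e^{-o(\tau)}$. Apply the two-constants theorem in the disc
$|z|<2$ slit along $[1-\delta,1]$. It gives a point $z\in[1-\delta,1]$ with
$|F(z)|\ge e^{-o(\tau)}$. We fix this $z$ and put $u(t)=\cT_V(t)g$. All estimates
below are uniform in $z$.

\emph{Step 3: low frequencies stay negligible.} Let
$\Phi(k)=c\operatorname{dist}(k_1,\Sigma)^\kappa$ with small $c>0$. This function
is $2\xi$-periodic in each variable. Hence $e^{\Phi(D_x)}$ commutes with
$e^{\pm2i\xi x_j}$, and it also commutes with $N+v\cdot\nabla_x$. Apply
Lemma~\ref{lem:mult} with Gevrey order $1/\kappa$ to $\nabla W_0$, $\chi$ and
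$\nabla\chi$. It shows that $e^{\Phi(D_x)}\nabla Ve^{-\Phi(D_x)}$ is bounded
independently of $\xi$. As $e^{\Phi(D_x)}g=g$, the energy estimate gives
$\norm{e^{\Phi(D_x)}u(t)}\le C$ on $[0,T]$. Consequently
$\one_{\{|D_x|<\xi/2\}}u(t)$ is negligible.

Let $\cT_0=\cT_{zW_0}$. Theorem~\ref{thm:diss} with $s=1$ and $\Theta=\xi/2$,
applied to the adjoint, gives
$\norm{\cT_0(h)\one_{\{|D_x|\ge\xi/2\}}}\le Ce^{-c\xi}$. Thus
\begin{equation}\label{eq:free}
 \cT_0(h)u(t)\ \text{ is negligible for }0\le t\le T .
\end{equation}

\emph{Step 4: localization.} For $t\le65h$, estimates \eqref{eq:g} and
\eqref{eq:E1} with $b=\rho/260$ show that $u(t)$ is negligible on
$\{|x|\ge2\rho\}$. For $t\ge64h$, estimate \eqref{eq:E2} with $b=\rho/8$ gives
\begin{equation}\label{eq:fast}
 \norm{u(t)}_{\{|x|\le\rho,\ |v|\ge\rho/(8h)\}}\le m+Ce^{-c\tau}.
\end{equation}
Now let $t\ge65h$. Choose a cutoff $\varphi(v)$ with bounded gradient, equal to
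$1$ for $|v|\le\rho/(8h)$ and supported in $|v|\le\rho/(4h)$. Duhamel's formula
reads
\[
 u(t)=\cT_0(h)u(t-h)+\int_0^h\cT_0(\sigma)\,\nabla W_\xi\cdot\nabla_v
 \bigl[\varphi u+(1-\varphi)u\bigr](t-\sigma)\,d\sigma .
\]
The first term is negligible by \eqref{eq:free}. The source containing
$\varphi u$ is bounded in $L^2(0,h;\cH)$ and supported in
$\{|x|\le\rho,\ |v|\le\rho/(4h)\}$. By \eqref{eq:E1}, its contribution on
$\{|x|\ge2\rho\}$ is negligible. By \eqref{eq:fast}, the source containing
$(1-\varphi)u$ has norm at most $C\norm{\nabla W_\xi}_\infty(m+Ce^{-c\tau})$ in
$L^2(0,h;\cH^{-1})$. With \eqref{eq:energy} we arrive at
\[
 m\le Ce^{-c\tau}+C\norm{\nabla W_\xi}_\infty\,m .
\]
The last term is absorbed by \eqref{eq:to0}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:neg}}

For a ball $B$ write $\omega_B=(\R^d\setminus B)\times\R^d$. Observability from
such sets is a local property of the potential.

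\begin{lemma}\label{lem:local}
Let $V_1=V_2$ on $2B$. If $K_{V_1}$ is observable from $\omega_{2B}$ in time $T$,
then $K_{V_2}$ is observable from $\omega_B$ in time $T$.
\end{lemma}

\begin{proof}
Let $u=\cT_{V_2}(\cdot)g$ and $I=\norm u_{L^2((0,T)\times\omega_B)}$. Choose
$\chi\in C_c^\infty(2B)$ equal to $1$ on $B$. The function $\chi u$ solves the
equation for $V_1$ with source $f=(v\cdot\nabla\chi)u$, and
$\norm f_{L^2(0,T;\cH^{-1})}\le CI$. Hence
$\norm{\chi u(t)-\cT_{V_1}(t)\chi g}\le CI$. Since $\chi u$ vanishes on
$\omega_{2B}$, the hypothesis gives $\norm{\chi u(T)}\le CI$.

The function $(1-\chi)u$ solves the equation for $V_2$ with source $-f$, and its
norm is at most $CI$ at some time in $(0,T)$. So
$\norm{(1-\chi)u(T)}\le CI$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:neg}]
First let $Q=0$. For a ball $B$ and $n\in\mathbb N$, let $\mathcal O_{B,n}$ be the
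set of $W\in X_s$ for which $K_W$ is observable from $\omega_B$ in time $n$ with
$C_{\rm obs}\le n$. This set is closed, because \eqref{eq:energy} implies
\[
 \norm{\cT_W(t)-\cT_{W'}(t)}\le C\norm{\nabla W-\nabla W'}_\infty,
 \qquad t\le n.
\]
We claim that it has empty interior. After a translation, $B=\{|x|<2\rho\}$.
Convolution with Gaussians shows that the real functions in $G^1$ are dense in
$X_s$. Let $W_0$ be such a function, and let $\mathcal U$ be a neighbourhood of
it. By \eqref{eq:to0}, there is $\delta>0$ such that $zW_0+W_\xi\in\mathcal U$ for
all $z\in[1-\delta,1]$ and all large $\xi$. By Proposition~\ref{prop:hide} with
$T=n$, one of these potentials is not in $\mathcal O_{B,n}$. This proves the
claim.

By Baire's theorem, the complement $\mathcal G$ of the union of the sets
$\mathcal O_{B,n}$, over all $n$ and all balls with rational centre and radius,
is a dense $G_\delta$ set. Observability persists if the time, the constant or
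the sensor set is increased. Hence every $W\in\mathcal G$ has the asserted
property.

For general $Q$ choose $Q_j\in X_s$ equal to $Q$ on $\{|x|\le j\}$. The set
$\bigcap_j(\mathcal G-Q_j)$ is a dense $G_\delta$. Suppose that $W$ belongs to it
and that $K_{Q+W}$ is observable from some $\omega_{2B}$. By
Lemma~\ref{lem:local}, $K_{Q_j+W}$ is then observable from $\omega_B$ for large
$j$, which contradicts $Q_j+W\in\mathcal G$.
\end{proof}

\section{Applications, extensions, and comparison to previous results}
\label{sec:appl}

\subsection{Analytic potentials}

\begin{proof}[Proof of Theorem~\ref{thm:an}]
(a) Theorem~\ref{thm:diss} with $s=1$ applies for all large $\Theta\ge t^{-3}$.
Summing over frequency shells, we find $c_1>0$ such that
\[
 \norm{e^{c_1|D_{x,v}|}\cT(t)}\le e^{Ct^{-3}},\qquad0<t\le1 .
\]
Cover $\R^{2d}$ by a lattice of equal balls $B_j$, in each of which $\omega$ has
density bounded below. For a function $f$ put
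\[
 M_j^2=\sum_\alpha\bigl(\delta^{|\alpha|}/|\alpha|!\bigr)^2
 \norm{\partial^\alpha f}^2_{L^\infty(2B_j)} .
\]
For small $\delta$, Sobolev's embedding gives
$\sum_jM_j^2\le C\norm{e^{c_1|D|}f}^2$. Proposition~\ref{prop:Ves} on each ball,
followed by H\"older's inequality, yields
$\norm f\le C\norm f_\omega^\theta\norm{e^{c_1|D|}f}^{1-\theta}$. For $\norm g=1$
and $t'\in[t/2,t]$ we obtain
\begin{equation}\label{eq:int}
 \norm{\cT(t)g}\le\norm{\cT(t')g}\le e^{Ct^{-3}}\norm{\cT(t')g}_\omega^\theta .
\end{equation}
Choose $t'$ with $\norm{\cT(t')g}_\omega\le\sqrt{2/t}\,I(t)$, and apply
Lemma~\ref{lem:tele} with $p=3$.

(b) Fix $q>3/(2/3-a)$, and put $p=2q-3>3$, $R=t^{-q}$ and $M=R^{4/3}$. Let
$u=\cT(t')g$, with $t'$ chosen as in (a) for the present set $\omega$.
Theorem~\ref{thm:diss} with $\Theta=R^2$ and Lemma~\ref{lem:conf} give
\[
 \norm{\one_{\{|D_v|\ge M\}}u}+\norm u_{\{\varrho>R\}}\le Ce^{-ct^{-p}} .
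\]
For $x\in E$, the section at $x$ of $\omega\cup\{\varrho>R\}$ is thick at scale
$L$, with density at least $e^{-CR^a}$. Proposition~\ref{prop:Kov} in the variable
$v$ therefore gives
\[
 \norm u_{E\times\R^d}\le e^{CMR^a}\bigl(\norm u_\omega+Ce^{-ct^{-p}}\bigr).
\]
By the choice of $q$ we have $MR^a=o(t^{-p})$. Insert this estimate into
\eqref{eq:int} for the thick set $E\times\R^d$, and apply Lemma~\ref{lem:tele}.
\end{proof}

\begin{example}
If $Q$ is non-degenerate, then $\varrho(x,v)\ge c|(x,v)|-C$. The set
\[
 \omega=\bigcup_{i,j\in\Z^d}\Lambda_{1/2}(i)\times\Lambda_{r_{ij}}(j),\qquad
 r_{ij}=\tfrac12e^{-\sqrt{|i|+|j|}},
\]
has finite volume and satisfies the hypothesis of Theorem~\ref{thm:an}(b) with
$a=1/2$. So observability from sets of finite volume, found in \cite{DSV} for
quadratic potentials, persists under analytic perturbations. For exactly
quadratic potentials, \cite{DSV} admits more sets, namely $a<1$ and thinning in
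$x$ as well.
\end{example}

\subsection{Compactly supported perturbations of quadratic operators}

Let $Q$ be a quadratic form and $B$ a ball. Then $K_Q$ is observable in every
time from the thick set $\omega_B=(\R^d\setminus B)\times\R^d$. This property is
unstable.

\begin{corollary}
Let $2<s\le\infty$. Every neighbourhood of $0$ in $X_s$ contains a function
$W\in C_c^\infty(B)$ such that \eqref{eq:KFP} with $V=Q+W$ is not
null-controllable from $\omega_B$ in any time.
\end{corollary}

\begin{proof}
Take a small $\widetilde W$ as in Theorem~\ref{thm:neg}, and let
$W=\chi\widetilde W$, where $\chi\in X_s\cap C_c^\infty(B)$ equals $1$ on a
smaller ball. The claim follows from Lemma~\ref{lem:local} and duality.
\end{proof}

In particular, the results of \cite{BJP,Al,DSV} on this equation cannot be proved
by any method that tolerates small smooth changes of the force, as Carleman
estimates do for the heat equation.

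\appendix
\section{The Kramers--Fokker--Planck operator}\label{app}

The closure of $K_V$ on $C_c^\infty(\R^{2d})$ is maximally accretive
\cite[Proposition~5.5]{HN}. We also use the standard variational theory, cf.\
\cite[Appendix~A]{De}. The vector field
$\mathcal Y=v\cdot\nabla_x-\nabla V\cdot\nabla_v$ is Lipschitz and divergence
free. Truncation and Friedrichs' lemma therefore show that every
$u\in L^2(0,T;\cH^1)$ with $(\partial_t+\mathcal Y)u\in L^2(0,T;\cH^{-1})$ is
continuous in $\cH$ and satisfies the energy identity
\[
 \frac d{dt}\norm u^2=2\Re\langle(\partial_t+\mathcal Y)u,u\rangle .
\]
For $g\in\cH$ and $f\in L^2(0,T;\cH^{-1})$, the problem $(\partial_t+K_V)u=f$,
$u(0)=g$, has a unique solution in this class. It is given by Duhamel's formula,
and
\begin{equation}\label{eq:energy}
 \sup_{[0,T]}\norm{u(t)}+\norm u_{L^2(0,T;\cH^1)}
 \le C_T\bigl(\norm g+\norm f_{L^2(0,T;\cH^{-1})}\bigr),
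\end{equation}
with $C_T$ independent of $V$. The same estimate holds with the norm of $f$ in
$L^1(0,T;\cH)$.

A Neumann series based on these estimates handles two kinds of time-dependent
perturbations of $K_V$. The first are those of sufficiently small norm from
$\cH^1$ to $\cH^{-1}$. The second are those bounded from $\cH^1$ to $\cH$, such as
bounded complex forces, for which one iterates over short time intervals. In both
cases the solution bounds depend only on $T$ and the norm of the perturbation. If
the perturbation depends holomorphically on a parameter, so does the solution.

\end{document}
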